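\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\A{\mathbb{A}}
\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}\def\GSp{\mathrm{GSp}}
\def\Re{\operatorname{Re}}\def\Res{\operatorname{Res}}\def\vol{\operatorname{vol}}
\def\bK{\mathbf{K}}\def\d{\mathrm{d}}\def\bsl{\backslash}
\def\fo{\mathfrak{o}}\def\fO{\mathfrak{O}}\def\fn{\mathfrak{n}}\def\fg{\mathfrak{g}}
\def\be{\mathbf{e}}\def\bi{\mathbf{i}}\def\bj{\mathbf{j}}\def\bm{\mathbf{m}}\def\br{\mathbf{r}}
\def\cH{\mathcal{H}}\def\cF{\mathcal{F}}\def\cD{\mathcal{D}}\def\eps{\varepsilon}

\begin{document}

\title[Unipotent coefficients for symplectic groups]{The unipotent coefficients of the Arthur trace formula for the symplectic groups of arbitrary rank}
\author{Claude}
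\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for the coefficient of every unipotent orbital integral in the Arthur trace formula for $\Sp(n)$ and $\GSp(n)$, for all $n$ and over any number field. The coefficient is a single residue, formed from the Dedekind zeta function and the Shintani zeta function in several variables for the space of symmetric matrices. The case $n=2$ is due to Hoffmann and Wakatsuki.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The geometric side of the Arthur trace formula for a reductive group $G$ over a number field $F$ consists of local distributions, the weighted orbital integrals, multiplied by global numbers $a^M(S,\gamma)$. Arthur \cite{A3} reduced these numbers to the case of unipotent $\gamma$. In that case he obtained them from an invariance argument \cite{A2}, which gives no formula.

Hoffmann and Wakatsuki \cite{HW} computed the coefficients for the symplectic groups of rank two, and found that the Shintani zeta function for binary quadratic forms occurs in them. For $\GL(n)$, Chaudouard treated two families of orbits in \cite{C1,C2} and has recently obtained all the coefficients \cite{C3}. Zeta integral expressions are known for the regular unipotent contribution \cite{H} and for the subregular contribution of $G_2$ \cite{FHW}. For symplectic groups of higher rank, the classes with $(u-1)^2=0$ have been studied for test functions attached to holomorphic discrete series \cite{W}.

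Here we determine $a^G(S,u)$ for $G=\Sp(n)$ and $\GSp(n)$, for every $n$ and every unipotent $u$, under the same assumption on $S$ as in \cite{HW}. Together with \cite{C3}, which covers the linear factors of the Levi subgroups, this gives all coefficients in the unipotent part of the trace formula for these groups. We do not treat mixed elements, whose centralizers involve other groups.

In contrast to $\GL(n)$, a geometric class usually contains infinitely many rational classes, and some of them have centralizers with extra split tori. We avoid regularizing these classes one by one. We pass to a larger symplectic group and to an orbit whose Jordan blocks have distinct even sizes. If we truncate its contribution by the heights of one canonical flag, the result can be computed from a zeta function. On the other hand, reduction theory expresses it by the contributions of all orbits from which the large one is induced. This relation can be inverted.

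Several ideas are borrowed. Bounding the slopes and then solving a Harder--Narasimhan recursion is the method of Schiffmann \cite{Sch} for bundles on curves. Such recursions for self-dual objects appear in \cite{Y,B}. The use of induced classes follows \cite{H}, and the counting estimates are of the kind used in \cite{C2,FL}. The continuation by Bochner's theorem is a standard device for multiple Dirichlet series \cite{DGH}.

\subsection{Basic objects}\label{basic}

Let $S$ be a finite set of places of $F$ containing the Archimedean places and those above $2$, so that $|2|_S=1$. For $v\notin S$, let $\fO_v$, $\pi_v$ and $q_v$ be the ring of integers, a prime element and the residue cardinality. We write $\zeta=\prod_{v\notin S}\zeta_v$ for the partial Dedekind zeta function and $c$ for its residue at $1$.

The group $\Sp(n)\subset\GL(2n)$ preserves $\langle w,w'\rangle={}^tw\left(\begin{smallmatrix}0&I_n\\-I_n&0\end{smallmatrix}\right)w'$. Let $\bK=\prod\bK_v$ be the standard maximal compact subgroup. We identify nilpotent elements $X$ with unipotent elements by $u=(1+X/2)(1-X/2)^{-1}$, an equivariant isomorphism over $\Z[1/2]$. Test functions on $\fg(F_S)$ are extended to $\fg(\A)$ by the characteristic functions of the $\fg(\fO_v)$.

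We give volume one to $\A/F$ and to $\fO_v$ for $v\notin S$. For $G=\Sp(n)$ or $\GL(l)$, we put on $G(F_v)$ the measure defined by a generator over $\Z$ of the invariant forms of top degree. On a nilpotent orbit we put the Liouville measure $\d X$ of the Kirillov--Kostant form $\operatorname{tr}(X[\cdot,\cdot])$. For $v\notin S$, both measures are divided by the volume of $\bK_v$. On $\GSp(n,\A)^1$ we take the measure for which the quotient $\A^1/F^\times$ has volume one. These choices fix $a^G(S,u)$ in the expansion
\begin{equation}\label{fine}
J_{\mathrm{unip}}(f)=\sum_M|W_0^M||W_0^G|^{-1}\sum_{u}a^M(S,u)\,J_M(u,f).
\end{equation}

Let $X\in\mathfrak{sp}(n,F)$ be nilpotent, with Jordan blocks of sizes $p_1\ge\dots\ge p_N>0$. The space $F^{2n}$ is an orthogonal sum of pieces of two kinds.
\begin{itemize}
\item A chain $w,Xw,\dots,X^{p_k-1}w$ of even length. We put $y_k=p_k/2$ and $\alpha_k=\langle X^{y_k}w,X^{y_k-1}w\rangle$.
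\item Two dual isotropic chains of odd length $p_k=p_{k+1}$. We put $(y_k,y_{k+1})=(\frac{p_k-1}2,\frac{p_k+1}2)$ and $(\alpha_k,\alpha_{k+1})=(1,-1)$.
\end{itemize}
With $y_{N+1}=0$ and $d_0=1$, we set
\[
m_k=y_k-y_{k+1},\qquad d_k=\alpha_1\cdots\alpha_k,\qquad E=\{k\mid m_k=-1\}.
\]
Thus $2|E|$ is the number of odd blocks. The vector $\bm=(m_k)$, possibly extended by zeros, is called the \emph{type} of $X$. It determines the geometric orbit, and $(\bm,d)$ determines the rational orbit.

\subsection{Summary of results on coefficients}

Let $s=(s_1,\dots,s_N)$. For $1\le i\le j\le N$ we put
\[
\sigma_{ij}=\sum_{k=i}^j(1+s_k),\qquad
\phi_{ij}(s)=\begin{cases}\zeta(\sigma_{ij})/\zeta(\sigma_{ij}+1)&\text{if }j<N,\\ \zeta(\sigma_{ij})&\text{if }j=N,\end{cases}
\]
\[
\gamma_k(s)=\prod_{i\le k\le j}\phi_{ij}(s),\qquad \Gamma(s)=\prod_{i\le j}\phi_{ij}(s),\qquad \gamma^{\bm}=\prod_k\gamma_k^{m_k}.
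\]
The function $s_k\gamma_k(s)$ is holomorphic at $0$ with value $c_k=c\,\zeta(2)\cdots\zeta(k)$. The derivatives of its logarithm at $0$ are the numbers from which the formula of \cite{C3} is built. The functions
\[
\Psi(s)=\frac{c^N}{s_1\cdots s_N\,\Gamma(s)},\qquad
\Delta(s)=\det\Big(-s_l\frac{\partial\log\gamma_k}{\partial s_l}\Big)_{1\le k,l\le N}
\]
are holomorphic at $0$ with value $1$. Their square roots are taken with value $1$ there.

Let $D_k(x)$ be the leading principal minor of order $k$ of a matrix $x$. For $v\notin S$ and $d\in(F_v^\times)^N$ we put
\[
Z_v(s;d)=(2\zeta_v(1))^N\int\prod_{k=1}^N|D_k(x)|_v^{s_k}\,\d x,
\]
integrated over the symmetric $x\in\mathrm M(N,\fO_v)$ with $D_k(x)\in d_k(F_v^\times)^2$ for all $k$. For $d\in(F_S^\times)^N$ and an idele $\mu$ we define
\[
\xi_N(s;d,\mu)=\sum_{d'}\prod_{v\notin S}Z_v(s;d'),
\]
where $d'_k$ runs over the classes in $\mu^kF^\times/(F^\times)^2$ whose $S$-component lies in $d_k(F_S^\times)^2$. Finally, we set
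\[
\xi_N^{\Sp}(s;d)=\xi_N(s;d,1),\qquad
\xi_N^{\GSp}(s;d)=\int_{\A^1/F^\times}\xi_N(s;d,\mu)\,\d\mu .
\]
The last integral is a finite average, because the integrand is invariant under squares and under $\prod_{v\notin S}\fO_v^\times$. Series of this kind go back to Shintani \cite{Sh} and F.~Sato \cite{Sa}. For $N=2$ they are the Shintani double zeta functions, studied over number fields in \cite{KTW}. We will see that $(s_1\cdots s_N)^2\xi_N$ is holomorphic at $0$. We write $\Res$ for the coefficient of $(s_1\cdots s_N)^{-1}$ in a Laurent expansion at $0$.

\begin{thm}\label{main}
Let $n\ge1$, and let $u\in\Sp(n,F)$ be unipotent, with $N$, $\bm$, $d$ and $E$ as above. Then
\[
a^{\Sp(n)}(S,u)=\frac{2^{(N-|E|)|S|}}{(2c)^N}\,
\Res\Big(\xi_N^{\Sp}(s/2;d)\;\gamma(s)^{\bm}\sqrt{\Psi(s)\Delta(s)}\Big).
\]
The same formula with $\xi_N^{\GSp}$ gives $a^{\GSp(n)}(S,u)$.
\end{thm}

The residues in the variables $s_k$ with $k\in E$ are evaluated in Proposition~\ref{double}. After that, only $\xi_{N-2|E|}$ and the Dedekind zeta function remain. We have $\xi_0=1$ and, by \eqref{poisson} below,
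\[
\xi_1^{\Sp}(s;\alpha)=2^{-|S|}\sum_\chi\chi_S(\alpha)L^S(1+s,\chi),
\]
where $\chi$ runs over the idele class characters with $\chi^2=1$ that are unramified outside $S$. For $\GSp$ only $\chi=1$ survives. Hence the Dedekind zeta function suffices if $u$ has no even block, and quadratic Hecke $L$-functions suffice if it has one. For instance, the regular class with $d_1=\alpha$ has the coefficient
\begin{equation}\label{regular}
\frac12\sum_\chi\chi_S(\alpha)\Res\Big(L^S(1+s/2,\chi)\,\zeta(1+s)^{n-1}\sqrt{-\zeta'(1+s)/c}\Big),
\end{equation}
where the square root is asymptotic to $1/s$. The appendix compares the case $n=2$ with \cite{HW}.

\section{Preliminaries}

Until Section~\ref{sgsp} we set $G=\Sp(n)$. The letter $\eps$ denotes small positive constants. The vectors $\be_k$ form the standard basis of $\Z^N$, which is ordered componentwise.

\subsection{Inducing subspaces}

Let a nilpotent element $X$ of $\mathfrak{gl}(l)$ or $\mathfrak{sp}(n)$ preserve a flag, assumed isotropic in the second case. Let $P=MN_P$ be its stabilizer and $\fo_M$ the geometric orbit of the projection $X_M$. The flag is \emph{inducing} if the orbit $\fo$ of $X$ is induced from $\fo_M$. By \cite{LS}, the set $\fo\cap(\overline{\fo_M}+\fn_P)$ is then one $P$-orbit, and the connected centralizer of $X$ lies in $P$. So the inducing flags belonging to given $(P,\fo_M)$ form one finite orbit under the centralizer. Over $F_S$, and over $F_v$ for $v\notin S$, we have
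\begin{equation}\label{ind}
\int_{\fo}\sum_{\cF}\varphi(X,\cF)\,\d X=\int_{\bK}\int_{\fo_M}\int_{\fn_P}\varphi\big(k^{-1}(X_M+Z)k,k^{-1}\cF_0\big)\,\d Z\,\d X_M\,\d k .
\end{equation}
Here $\cF$ runs over the rational flags in that orbit, $\cF_0$ is the flag of $P$, and $\d k$ is normalized by the Iwasawa decomposition. Indeed, the Kirillov--Kostant form pairs $\fn_P$ with $\fg/\mathfrak p$ by the trace form and induces the form of $\fo_M$ on the remaining subquotient. Thus the two volume forms agree up to sign and a power of $2$. The subscript $v$ will denote Euler factors. The zero orbit of $\mathfrak{gl}(k)$ has mass $\zeta_v(1)\cdots\zeta_v(k)=\gamma_{k,v}(0)$ at $v\notin S$.

A nilpotent endomorphism $Y$ with Jordan chains of lengths $y_1\ge\dots\ge y_N\ge0$ is said to have \emph{type} $(y_k-y_{k+1})_k$. A nilpotent $X\in\mathfrak{sp}(n)$ of type $\br$ is \emph{strict} if $r_k\ge1$ for $1\le k\le N$. Its blocks then have distinct even sizes. Its centralizer is the semidirect product of $\{\pm1\}^N$ and a unipotent group, and the rational orbits of this type are classified by $d$ modulo squares.

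\begin{lem}\label{subsp}
{\rm(i)} The inducing subspaces of an endomorphism $Y$ of type $\br$ are the spaces $U_\bj$, $0\le\bj\le\br$, spanned by the last $j_k+\dots+j_N$ vectors of the $k$-th chain for all $k$. The types of $Y$ on $U_\bj$ and on the quotient are $\bj$ and $\br-\bj$.

{\rm(ii)} Let $X$ be strict with invariants $(\br,d)$. If $U$ is inducing and $X|_U$ has type $\bj$, then $X$ has type $\bm=\br-\bj$ on $U^\perp/U$. Every symplectic type $\bm\le\br$ arises from exactly $2^{|E|}$ subspaces, where $E=\{k\mid m_k=-1\}$. They are rational if and only if $-d_{k-1}d_{k+1}$ is a square for all $k\in E$. The even chains of $U^\perp/U$ keep their invariants $\alpha_k$.
\end{lem}

\begin{proof}
Induction adds types in both cases. For $\GL$ this is \cite[\S7.2]{CM}. For $\Sp$ it suffices, by transitivity, to induce with the zero orbit of $\GL(k)$. By \cite[\S7.3]{CM}, this adds $2$ to the first $k$ parts, except that a pair of odd parts $(p,p)$ in positions $k,k+1$ becomes $(p+1,p+1)$. In either case the type increases by $\be_k$.

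By conjugacy, it remains to exhibit subspaces with the right types. This is immediate in (i). In (ii), take the last $j_k+\dots+j_N$ vectors of the $k$-th chain, but one vector less if $k\in E$. For $k\in E$, the chains $k$ and $k+1$ now have equal length in the symplectic subquotient. Their last vectors span a plane with the quadratic form $\pm\operatorname{diag}(\alpha_k,\alpha_{k+1})$, and we adjoin one of its two isotropic lines. The resulting subspaces have the required properties and form one orbit under $\{\pm1\}^N$.
\end{proof}

In particular, a strict $X$ has a unique inducing subspace of type $\be_k$, namely $U_{\be_k}(X)=\ker X\cap\operatorname{im}X^{p_k-1}$.

\subsection{Heights}

We use the standard $\bK_v$-invariant norms $\|\cdot\|_v$ on exterior powers, extended to $\overline{F_v}$, and their product $\|\cdot\|$. For a rational subspace $U$ with rational generator $\omega$ of $\det U$ and an adelic matrix $g$, we put
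\[
h(U,g)=-\log\|g^{-1}\omega\|.
\]

Let $\cH_\br$ be the space of real functions $h$ on $\{\bj\in\Z^N\mid0\le\bj\le\br\}$ with $h(0)=0$. We write $h(\be)$ for the vector of the $h(\be_k)$ with $r_k>0$, and
\[
\partial_{kl}h(\bj)=h(\bj+\be_k)+h(\bj+\be_l)-h(\bj)-h(\bj+\be_k+\be_l).
\]
These second differences determine $h$ up to a linear function.

Let $Y$ have type $\br$ over $F_v$, and let $\omega_\bj$ be the exterior product of the vectors of a Jordan basis that span $U_\bj$. The function $h_Y(\bj)=-\log\|\omega_\bj\|_v$ satisfies
\begin{equation}\label{second}
\partial_{kl}h_Y(\bj)=-\log\big\|{\textstyle\bigwedge^{\min(k,l)}}Y'\big\|_v ,
\end{equation}
where $Y'$ is the map induced on $U_{\bj+\be_k+\be_l}/U_\bj$. This holds because the two intermediate spaces are the image and the kernel of $Y'$. We choose the basis so that $h_Y(\br-\be_k)=h_Y(\br)$ whenever $r_k>0$. Then $h_Y$ depends only on $Y$.

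For a strict type $\br$, fix $X_0$ of that type with $\alpha_k=(-1)^k$, whose chains consist of standard basis vectors up to sign. Each inducing subspace $U$ of $X_0$ is spanned by basis vectors and by sums or differences of two of them. Let $\omega_U$ be their exterior product. For $X=g^{-1}X_0g$ with $g\in G(\overline{F_v})$, we put
\[
h_X(g^{-1}U)=-\log\|g^{-1}\omega_U\|_v .
\]
This is well defined, since the centralizer of $X_0$ permutes the $\pm\omega_U$. We write $h_X(\be)$ for the vector of the $h_X(U_{\be_k}(X))$. If $U$ is inducing for $X$ of type $\bj$, the values of $h_X$ at the inducing subspaces of $X|_U$ form a function $h_{X,U}\in\cH_\bj$. It differs from $h_{X|_U}$ by a linear function. Over $F_S$, all local heights are summed over $v\in S$.

\subsection{Weight factors}

We use the truncation parameter $T=\tau(n,n-1,\dots,1)$ with $\tau$ large, and write $T(l)$ for the sum of its first $l$ entries. Arthur's function $F^G(g,T)$ is the characteristic function of the set where $h(U,g)\le T(\dim U)$ for all isotropic $U$. For a geometric nilpotent orbit $\fo$, there is a polynomial $J_\fo^T(f)$ in $T$ with
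\begin{equation}\label{arthur}
\int_{G(F)\bsl G(\A)}F^G(g,T)\sum_{X\in\fo(F)}f(g^{-1}Xg)\,\d g=J_\fo^T(f)+O(e^{-\eps\tau}),
\end{equation}
uniformly for $f$ in compact sets. Its value $J^0_\fo(f)$ at $T=0$ is the sum of those terms of \eqref{fine} in which $u$ induces $\fo$. See \cite[Theorem 4.2 and \S8]{A2}, and also \cite[Th\'eor\`eme 3.2.1]{C2} and \cite{FL}.

By \eqref{ind} and the integral formula for $J_M(u,f)$ (cf.\ \cite[\S2.4]{HW}), we have
\begin{equation}\label{density}
J_\fo^0(f)=\int_{\fo(F_S)}f(X)\cD(X)\,\d X,\qquad
\cD(X)=a^G(S,X)+\sum_\cF c_\cF\,w(X,\cF).
\end{equation}
Here $\cF$ runs over the nontrivial inducing flags over $F_S$ that have the same types at all $v\in S$. The number $c_\cF$ depends only on the $G(F_S)$-orbit of $(X,\cF)$, and $w$ is Arthur's weight factor, which is continuous.

We restate the construction of $w$ from \cite[\S\S3--5]{A4} in terms of flags. Let $P_1=MN_1$ be the stabilizer of $\cF$. Take $X'\in A+\fo_M+\fn_1$, where $A$ is a regular element of the center of $\operatorname{Lie}M$. The generalized eigenspaces of $X'$ split $\cF$, completed by orthogonal complements. Arranged in the order given by a parabolic subgroup $P$ with Levi component $M$, they form another flag $\cF_P(X')$. They also identify the determinants of the graded pieces of the two flags.

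Arthur proves that $\cF_P(X')$ has a limit $\cF_P$ as $X'\to X$. Moreover, each of these identifications has a nonzero limit $\psi$ after multiplication by a monomial in the reduced roots $\beta(A)$. The monomial is determined by this property. The weight $w(X,\cF)$ is a homogeneous polynomial of positive degree in the numbers $\log\|\psi\|_S$. Arthur uses the factors $a^\beta-a^{-\beta}\sim2\beta(A)$ on the group, which makes no difference since $|2|_S=1$. Note that $\cF_P$ is again inducing, because $X$ lies in the corresponding set $\overline{\fo_M}+\fn$.

\begin{lem}\label{units}
Let $U$ be inducing for $X_0$. For every inducing flag of $X_0$ on $U^\perp/U$, the maps $\psi$ are isomorphisms of lines over $\Z[1/2]$.
\end{lem}

\begin{proof}
Refine the flag by the kernels of the powers of $X_0$ on its isotropic graded pieces. The identifications for the old flag are tensor products of those for the new one. The roots outside $M$ restrict to $\pm1$ or $\pm2$ times reduced roots. By uniqueness of the monomials, the old maps $\psi$ are tensor products of new ones up to units of $\Z[1/2]$. So we may assume that $X_0$ vanishes on those pieces.

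The identifications are transitive in $P$, and so are their normalized limits, up to sign. Hence it suffices to treat adjacent parabolic subgroups. The question then concerns one subquotient, with Levi subgroup $\GL(k)\times\GL(l)\subset\GL(k+l)$ or $\GL(k)\times\Sp(l)\subset\Sp(k+l)$.

By the proof of Lemma~\ref{subsp}, this subquotient has a Jordan basis over $\Z[1/2]$ in which both flags are coordinate flags. In the symplectic case, we may first have to replace the generators $w,w'$ of two even chains of equal length by $w\pm w'$. Each basis vector then pairs with exactly one other, and the pairing is a unit.

We compute the limit along $X'=X_0+A$ with $A$ diagonal, depending linearly on one parameter $a$. On a chain $w,\dots,X_0^bw$, the matrix $X'$ is bidiagonal. Its diagonal entries lie in $\{0,\pm a\}$ and vanish except at the ends. The eigenvector beginning with $w$ is therefore $w+\dots\pm2^{-i}a^{-b}X_0^bw$ with $i\in\{0,1\}$, whenever it is needed. Thus $\psi$ maps a product of basis vectors to a unit times such a product. In the symplectic case, the remaining determinant is obtained by duality.
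\end{proof}

We call a function of $\sigma\to\infty$ \emph{null} if it is the sum of a polynomial without constant term and a term $O(e^{-\eps\sigma})$. Null functions form an algebra that contains no nonzero constant.

\begin{prop}\label{points}
Every strict $G(F_S)$-orbit contains a family $X_\sigma$ with the following property. Let $U=(U_v)_{v\in S}$ be inducing for $X_\sigma$, with all $U_v$ of one type. Then $h_{X_\sigma}(\be)$ and $h_{X_\sigma,U}$ are null. So is $\cD(X'_\sigma)-a^{\Sp(U^\perp/U)}(S,X'_\sigma)$, where $X'_\sigma$ is the element induced on $U^\perp/U$.
\end{prop}

Here $U^\perp/U$ is identified with the standard space by means of $\bK_S$.

\begin{proof}
Rescaling the two halves of each chain shows that the orbit contains $g^{-1}X_0g$ with $g_v\in G(\overline{F_v})$ diagonal. Fix a generic point $H$ of $\R^n$. Multiplying $g$ by diagonal elements of $G(F_S)$, we can arrange that
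\[
\log|g_v|_v=\sigma H/|S|+O(1),\qquad \sum_{v\in S}\log|g_v|_v=\sigma H .
\]
The second equality is achieved by an adjustment at one Archimedean place.

The nonzero coordinates of $\omega_U$ are $\pm1$, and their positions depend only on the type. The same coordinate of $g_v^{-1}\omega_U$ dominates the others exponentially at every $v\in S$. Hence the heights of all inducing subspaces of constant type are null.

By Lemma~\ref{units}, each $\log\|\psi\|_v$ is an integral combination of such local heights plus $i\log|2|_v$. The integer $i$ is independent of $v$, because flags with the same types are conjugate under $\{\pm1\}^N$. Thus $\log\|\psi\|_S$ is null, and so are the weights in \eqref{density}.
\end{proof}

\subsection{A Tauberian lemma}

We write $\hat\rho(\lambda)=\langle\rho,e^{-\lambda}\rangle$ for the Laplace transform of a distribution on a real vector space $\cH$. We say that $\rho$ \emph{decays} if $\hat\rho$ is holomorphic and of polynomial growth for $\|\Re\lambda\|<\eps$. Such a $\rho$ can be paired with polynomials.

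\begin{lem}\label{tauber}
Let $\nu$ and $\nu_0$ be positive measures with $\nu=\rho*\nu_0$, where $\rho$ decays. Let $\ell:\cH\to\R^b$ be linear. Suppose that $\nu_0\{\ell\le t\}$ has polynomial growth and equals a polynomial $\Pi(t)$ on an open cone. Then, on closed subcones,
\[
\nu\{\ell\le t\}=\langle\rho,\Pi(t-\ell(\cdot))\rangle+O(e^{-\eps\|t\|}).
\]
\end{lem}

\begin{proof}
Convolve with a smooth approximate identity of radius $r\le1$. By a shift of contour, $\rho$ becomes a function of size $O(r^{-K}e^{-\eps\|h\|})$ with $K$ fixed. So the formula holds for the smoothed measure with error $O(r^{-K}e^{-\eps\|t\|}+r\|t\|^K)$. By positivity, $\nu\{\ell\le t\}$ lies between the smoothed quantities at two points $t+O(r)$. Take $r=e^{-\eps'\|t\|}$ with $\eps'$ small.
\end{proof}

\section{Shintani zeta function for the space of symmetric matrices}

\subsection{Local zeta functions}

For $k<N$, let $\eta_k$ be the quadratic character attached to $-d_{k-1}d_{k+1}$, and put $\eta_N=0$.

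\begin{lem}\label{local}
Uniformly for $v\notin S$ and $\Re s_1,\dots,\Re s_N\ge-\eps$,
\[
Z_v(s;d)=O(q_v^{-3/2})+\begin{cases}1&\text{if all $d_k$ have even valuation,}\\
(1+\eta_k(\pi_v))\,q_v^{-1-s_k}&\text{if only $d_k$ has odd valuation,}\\
0&\text{otherwise.}\end{cases}
\]
\end{lem}

\begin{proof}
The Schur complement of a unimodular leading block is again uniformly distributed. So the matrices whose $D_k$ are all units give the first main term.

Suppose that $D_k$ has valuation one and the other minors are units. For $k<N$, the Schur complement begins with a block $\left(\begin{smallmatrix}a&b\\b&a'\end{smallmatrix}\right)$ in which $a$ has valuation one and $b$ is a unit. Hence $-D_{k-1}D_{k+1}$ is a square, and the other square classes are equidistributed. This gives the second main term, and the case $k=N$ is immediate.

These sets have total measure $(1-q_v^{-1})^N(1+Nq_v^{-1})=1-O(q_v^{-2})$. Since $D_k=x_{kk}D_{k-1}+\cdots$, induction gives $\int|D_k|^{-a}\d x\le(\int_{\fO_v}|x|^{-a}\d x)^k$ for $0<a<1$. H\"older's inequality now bounds the remaining integral.
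\end{proof}

\subsection{Meromorphic continuation}

We fix $d$ and $\mu$ and write $\xi_N(s)$.

\begin{prop}\label{cont}
The series $\xi_N(s)$ converges absolutely when all $\Re s_k>0$. The function $(s_1\cdots s_N)^2\xi_N(s)$ extends holomorphically to the domain where all $\Re s_k>-\eps$, with polynomial growth in vertical strips.
\end{prop}

\begin{proof}
The number of $d'$ whose valuations outside $S$ have prescribed parities is bounded. So the convergence follows from Lemma~\ref{local}.

Fix $k$. Poisson summation over $F^\times/(F^\times)^2$ in the variable $d'_k$ gives
\begin{equation}\label{poisson}
\xi_N(s)=2^{-|S|}\sum_{(d_i')_{i\ne k}}\ \sum_{\chi^2=1}\chi(\mu^k)\chi_S(d_k)\prod_{v\notin S}\hat Z_v,
\end{equation}
where $\chi$ runs over idele class characters and
\[
\hat Z_v=\frac12\sum_{d'_k\in F_v^\times/(F_v^\times)^2}\chi_v(d'_k)Z_v(s;d').
\]
The infinite products are justified by dominated convergence. The characters $\eta_i$ attached to $d'$ are idele class characters, since $\mu^{i-1}\mu^{i+1}$ is a square.

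Let $\Sigma$ be the set of $v\notin S$ at which $\chi$ is ramified or some $d_i'$ with $i\ne k$ has odd valuation. For $v\notin S\cup\Sigma$ we have
\[
\hat Z_v=1+\chi(\pi_v)(1+\eta_k(\pi_v))q_v^{-1-s_k}+O(q_v^{-3/2}).
\]
For $v\in\Sigma$ we have $\hat Z_v=O(q_v^{-3/2})$, apart from an additional term $O(q_v^{-1-\Re s_i})$ in two cases. In both, $d_i'$ is the only entry with $i\ne k$ of odd valuation, and either
\begin{itemize}
\item $|i-k|>1$ and $\chi_v$ is unramified, or
\item $|i-k|=1$.
\end{itemize}

We extract $L^S(1+s_k,\chi)L^S(1+s_k,\chi\eta_k)$ from the Euler product, omitting the second factor if $k=N$. The product of the conductors has exponent $0$ at $v$ in the first case, at most $1$ in the second, and at most $2$ always. For $\Re s_k\ge-\eps$, the convexity bound costs this product to the power $\eps/2+o(1)$. Hence $s_k^2$ times \eqref{poisson} converges normally, with polynomial growth, in the tube
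\[
\Re s_k>-\eps,\qquad \Re s_{k\pm1}>\eps/2,\qquad \Re s_i>0\quad(|i-k|>1).
\]

The union of these $N$ tubes is connected. With $\be_0=\be_{N+1}=0$ we have
\[
\sum_kk(N+1-k)\big(-\be_k+\tfrac12\be_{k-1}+\tfrac12\be_{k+1}\big)=-(1,\dots,1).
\]
So its convex hull contains a domain of the asserted form, and Bochner's tube theorem gives the continuation. The continuation of a bounded function has the same bound. Applying this after division by a power of $\prod(s_k+2)$ gives the growth.
\end{proof}

\subsection{The double poles}

For $k\in E$, the factor $\gamma_k^{-1}$ in Theorem~\ref{main} vanishes at $s_k=0$. So only the coefficient of $s_k^{-2}$ in $\xi_N$ matters. The following formula computes it, and can be applied to all $k\in E$ in turn.

\begin{prop}\label{double}
Let $k<N$ and $-d_{k-1}d_{k+1}\in(F_S^\times)^2$. On the hyperplane $s_k=0$ we have
\[
s_k^2\,\xi_N(s;d,\mu)=\frac{c^2}{2^{|S|}\zeta(2)}\prod_{i<k}\phi_{ik}(2s)\prod_{j>k}\phi_{kj}(2s)\;\xi_{N-2}(\bar s;\bar d,\mu),
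\]
where
\begin{align*}
\bar s&=(s_1,\dots,s_{k-2},\ s_{k-1}+s_{k+1}+1,\ s_{k+2},\dots,s_N),\\
\bar d&=(d_1,\dots,d_{k-1},-d_{k+2},\dots,-d_N).
\end{align*}
For $k=1$, the middle entry of $\bar s$ is omitted.
\end{prop}

\begin{proof}
In \eqref{poisson}, only the terms with $\chi=\eta_k=1$ have a double pole. Each contributes $2^{-|S|}c^2\prod_v\zeta_v(1)^{-2}\hat Z_v$, evaluated at $s_k=0$.

Let $\GL(2,\fO_v)$ act on the coordinates $k,k+1$. It fixes the other minors up to unit squares, while $D_k$ runs through the values of a binary form of determinant $D_{k-1}D_{k+1}$. If that form is split, the average of the Dirac distribution $\delta(D_k)$ is $2(1+q_v^{-1})^{-1}|D_{k-1}D_{k+1}|^{-1/2}$. Thus in $\hat Z_v$ we may replace $\d x$ by
\[
\tfrac12(1+q_v^{-1})\,|D_{k-1}D_{k+1}|^{1/2}\,\delta(D_k)\,\d x .
\]

On $D_k=0$, let $a\in\fO_v^k$ be a primitive vector in the radical of the leading block. Let $b=(b_{k+1},\dots,b_N)$ consist of the remaining entries of ${}^tax$. Then $\delta(D_k)\d x$ is the standard measure for $a\in\mathbb P^{k-1}$ times the normalized Haar measure on the lattice of $x$ with given $a$. The form $\bar x$ induced on $a^\perp/a$ is uniformly distributed. Up to unit squares,
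\[
D_j(x)=\begin{cases}\gcd(a_{j+1},\dots,a_k)^2D_j(\bar x)&(j<k),\\
-\gcd(b_{k+1},\dots,b_j)^2D_{j-2}(\bar x)&(j>k).\end{cases}
\]
Summing geometric series, the integral over $a$ is $\prod_{i<k}\phi_{ik,v}(2s)$ and the integral over $b$ is $\zeta_v(1)^{-1}\prod_{j>k}\phi_{kj,v}(2s)$. Therefore $\zeta_v(1)^{-2}\hat Z_v$ is the product of $\zeta_v(2)^{-1}Z_v(\bar s;\bar d')$ and the factors $\phi$.
\end{proof}

\section{Nilpotent orbits of the general linear group}

\subsection{Local distribution of heights}

Fix $v\notin S$. A random integral matrix is one distributed according to normalized Haar measure, and $\mathbb E$ denotes expectation.

\begin{lem}\label{random}
Let $b\in\mathrm M(N,\fO_v)$ be random, and let $b_{l,k}$ be its upper left $l\times k$ corner. Then
\[
\mathbb E\prod_l|D_l(b)|^{s_l}=\frac{\Gamma_v(s)}{\Gamma_v(0)},\qquad
\mathbb E\prod_l\big\|{\textstyle\bigwedge^{\min(k,l)}}b_{l,k}\big\|^{s_l}=\frac{\gamma_{k,v}(s)}{\gamma_{k,v}(0)} .
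\]
\end{lem}

\begin{proof}
In this proof we divide each $\phi_{ij,v}$ by its value at $0$. The $i$-th row modulo the span of the preceding ones is random in a lattice of rank $N+1-i$. It contributes $\phi_{iN,v}$, which proves the second formula for $k=N$.

For Haar-distributed $\kappa\in\GL(N,\fO_v)$, the Gindikin--Karpelevich formula reads $\mathbb E\prod_l|D_l(\kappa)|^{s_l}=\prod_{i\le j<N}\phi_{ij,v}$. Replacing $b$ by $b\kappa$, we get the first formula.

For general $k$, multiply the first $k$ columns on the right by a Haar-distributed $\kappa\in\GL(k,\fO_v)$. Given the original columns, the ratios $|D_l|/\|\bigwedge^{\min(k,l)}b_{l,k}\|$ with $l\le k$ are distributed as the $|D_l(\kappa)|$. Those with $l>k$ are independent of them and are distributed as the absolute leading minors of a random matrix of size $N-k$. One sees this by applying the left kernels of the $b_{l,k}$ to the other columns. Dividing the first formula by the resulting factors $\prod_{j<k}\phi_{ij,v}$ and $\prod_{i>k}\phi_{ij,v}$ gives the second.
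\end{proof}

Let $\br\ge0$. By \eqref{ind}, the integral points of the orbit of type $\br$ have mass $\gamma_v(0)^\br$. After normalization, they are distributed as the $\bK_v$-conjugates of a random element of $\fn_P(\fO_v)$, where $P$ has $r_k$ blocks of size $k$ in any order. So for $\bj\le\br$ we may write
\begin{equation}\label{blocks}
Y=\begin{pmatrix}Y_1&b\\0&Y_2\end{pmatrix}
\end{equation}
with $Y_1,Y_2,b$ independent, where $Y_1$ and $Y_2$ have types $\bj$ and $\br-\bj$. The restriction of $h_Y$ to $\bi\le\bj$ is $h_{Y_1}$ plus a linear function, and $h_Y(\bj+\bi)-h_Y(\bj)=h_{Y_2}(\bi)$.

We put $L_{\br,v}(\lambda)=\mathbb E\,e^{-\lambda(h_Y)}$. Let $\varpi$ run through the functions $\varpi_{k,i}(\bj)=\min(j_k,i)$ with $0<i<r_k$. A vector $s$ with $s_k=0$ whenever $r_k=0$ is regarded as the linear form $h\mapsto s\cdot h(\be)$.

\begin{prop}\label{law}
For such $s$, and uniformly for $\|\Re\lambda\|<\eps$, we have
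\[
L_{\br,v}(s)=\frac{\gamma_v(s)^\br\,\Gamma_v(0)}{\gamma_v(0)^\br\,\Gamma_v(s)},\qquad
L_{\br,v}(\lambda)=\prod_\varpi\frac{\zeta_v(1+\lambda(\varpi))}{\zeta_v(1)}+O(q_v^{-3/2}).
\]
\end{prop}

\begin{proof}
Take \eqref{blocks} with types $\br$ and $\be_k$. The normalization of heights gives
\[
h_Y(\be_l)=h_{Y_1}(\be_l)+\partial_{kl}h_Y(\br-\be_l).
\]
The spaces $U_{\br-\be_l}(Y_1)$ form a flag. In an integral basis adapted to it, the last term is $-\log\|\bigwedge^{\min(k,l)}b_{l,k}\|$ by \eqref{second}. Hence $L_{\br+\be_k,v}(s)=L_{\br,v}(s)\gamma_{k,v}(s)/\gamma_{k,v}(0)$, and by iteration
\[
L_{2\br,v}(s)=L_{\br,v}(s)\,\gamma_v(s)^\br/\gamma_v(0)^\br .
\]
Now take \eqref{blocks} with both types equal to $\br$. Then
\[
h_Y(\be_l)=h_{Y_1}(\be_l)+h_{Y_2}(\be_l)+\partial_{ll}h_Y(\br-\be_l).
\]
If the basis is also adapted to the flag of the $U_{\be_l}(Y_2)$, the last term is $-\log|D_l(b)|$. Thus $L_{2\br,v}(s)=L_{\br,v}(s)^2\,\Gamma_v(s)/\Gamma_v(0)$. Comparison gives the first formula.

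Each $\partial_{kl}h_Y(\bj)$ is distributed as $-\log\|\bigwedge^{\min(k,l)}b_{l,k}\|$. So $h_Y$ has small exponential moments bounded uniformly in $v$. For $k\ne l$, this difference vanishes outside an event of probability $O(q_v^{-2})$. Choose $P$ so that blocks of equal size are adjacent. If all differences with $k\ne l$ vanish, then $h_Y=-\sum\log|\det b^{k,i}|\,\varpi_{k,i}$, where the $b^{k,i}$ are the independent square blocks next to the diagonal. H\"older's inequality gives the second formula.
\end{proof}

\subsection{Global distribution of heights}

By Proposition~\ref{law}, the formula
\begin{equation}\label{rho}
\hat\rho_\br(\lambda)=\prod_kc_k^{r_k}\prod_\varpi\frac{\lambda(\varpi)\zeta(1+\lambda(\varpi))}{c}
\prod_{v\notin S}\Big(L_{\br,v}(\lambda)\prod_\varpi\frac{\zeta_v(1)}{\zeta_v(1+\lambda(\varpi))}\Big)
\end{equation}
defines a decaying distribution $\rho_\br$ on $\cH_\br$, and
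\begin{equation}\label{rhos}
\hat\rho_\br(s)=\Psi(s)\prod_k(s_k\gamma_k(s))^{r_k}.
\end{equation}
Let $C_\br\subset\cH_\br$ be the cone of functions
\[
a(\bj)=\sum_k\sum_{i\le j_k}a_{k,i},\qquad a_{k,1}\ge\dots\ge a_{k,r_k},
\]
with the measure $\vol_\br=\prod\d a_{k,i}$. It is generated by the $\varpi$ and all linear functions.

\begin{lem}\label{unfold}
Let $\fo_\br\subset\mathfrak{gl}(l)$ be the orbit of type $\br$, and put $\nu_\br=\rho_\br*\vol_\br$. Then $\nu_\br$ is a positive measure. For a test function $\varphi\ge0$ and a function $\Phi\ge0$ on $\cH_\br$,
\begin{multline*}
\int_{\GL(l,F)\bsl\GL(l,\A)}\sum_{Y\in\fo_\br(F)}\varphi(g^{-1}Yg)\,\Phi\big((h(U_\bj(Y),g))_\bj\big)\,\d g\\
=\int_{\fo_\br(F_S)}\varphi(Y)\int\Phi(h+h_Y)\,\d\nu_\br(h)\,\d Y .
\end{multline*}
\end{lem}

\begin{proof}
There is one rational orbit. Let $e$ be the number of $k$ with $r_k>0$. The centralizer is an extension of a product of $e$ general linear groups by a unipotent group, so its Tamagawa number is one. The determinants on the $U_{\be_k}$ form a basis of its characters. Integration over its adelic quotient therefore produces Lebesgue measure on the linear functions.

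The remaining measure outside $S$ is $c^e\prod_v\zeta_v(1)^{-e}\d Y_v$, restricted to integral points. Its image under $\sum_vh_{Y_v}$ has Laplace transform
\[
c^e\prod_{v\notin S}\zeta_v(1)^{-e}\gamma_v(0)^\br L_{\br,v}(\lambda)=\hat\rho_\br(\lambda)\prod_\varpi\lambda(\varpi)^{-1}
\]
when $\Re\lambda$ is small and positive on the $\varpi$. This proves the lemma.
\end{proof}

\subsection{A generating function}

Call $t\in\cH_\bj$ \emph{concave} if all its second differences are positive. For such $t$ and $\theta_k>t(\be_k)$, we put
\[
\Pi_\bj(\theta,t)=\vol_\bj\{a\in C_\bj\mid a(\be)\le\theta,\ a-t\text{ is maximal at }\bj\}.
\]
Only the $\theta_k$ with $j_k>0$ occur here.

This is a polynomial in $(\theta,t)$. Indeed, in the coordinates $\theta_k-a_{k,i}$, the set is a fundamental domain for $\prod_k\mathfrak S_{j_k}$ acting on a polymatroid. That polymatroid belongs to the increasing submodular function $\bi\mapsto\theta\cdot\bi+t(\bj-\bi)-t(\bj)$. Its support function depends linearly on this function \cite{E}, so Minkowski's theorem applies. We define the polynomial
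\[
B_\bj(\theta,t)=\big\langle\rho_\bj,\ h\mapsto\Pi_\bj(\theta-h(\be),t-h)\big\rangle,\qquad B_0=1 .
\]
Both $\Pi_\bj$ and $B_\bj$ are invariant under $(\theta,t)\mapsto(\theta+h(\be),t+h)$ for linear $h$.

The functions $z_k=1/\gamma_k(s)$ are local coordinates at $s=0$, and the $z_k/s_k$ are units.

\begin{prop}\label{gen}
As formal power series,
\[
\sum_{\bj\ge0}B_\bj(\theta,0)\,z^\bj=e^{s\cdot\theta}\sqrt{\Psi(s)/\Delta(s)}.
\]
\end{prop}

\begin{proof}
For $h\in\cH_\br$ put $h^\vee(\bi)=h(\br-\bi)-h(\br)$. We claim that
\begin{equation}\label{cut}
\prod_k\frac{(\theta_k+\theta'_k)^{r_k}}{r_k!}=\sum_{0\le\bj\le\br}\Pi_\bj(\theta,t)\,\Pi_{\br-\bj}(\theta',t^\vee).
\end{equation}
We may assume that $t$ is concave and that $\theta,\theta'$ are large. The left side is the volume of the set of $a\in C_\br$ with $-\theta_k'\le a_{k,i}\le\theta_k$. We divide this set according to the point $\bj$ where $a-t$ is maximal.

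Since $a-t$ is supermodular, it is enough to test maximality against $\bi\le\bj$ and $\bi\ge\bj$. These two sets of conditions involve the $a_{k,i}$ with $i\le j_k$ and with $i>j_k$, respectively. They imply
\[
a_{k,j_k}\ge t(\bj)-t(\bj-\be_k)>t(\bj+\be_k)-t(\bj)\ge a_{k,j_k+1}.
\]
They also imply the upper bound $\theta_k$ if $j_k=0$, and the lower bound $-\theta_k'$ if $j_k=r_k$. So each piece is a product, which proves \eqref{cut}.

Next let $\lambda(h)=\lambda_1(h)+\lambda_2(h^\vee)$, where $\lambda_1\in\cH_\bj^*$ and $\lambda_2\in\cH_{\br-\bj}^*$ vanish on linear functions. In \eqref{blocks}, the restriction of $h_Y^\vee$ is $h_{{}^tY_2}$ plus a linear function, and ${}^tY_2$ is distributed as $Y_2$. Hence $L_{\br,v}(\lambda)=L_{\bj,v}(\lambda_1)L_{\br-\bj,v}(\lambda_2)$. Moreover, $\lambda(\varpi_{k,i})$ equals $\lambda_1(\varpi_{k,i})$, $0$ or $\lambda_2(\varpi_{k,r_k-i})$ according as $i<j_k$, $i=j_k$ or $i>j_k$. By \eqref{rho},
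\[
\hat\rho_\br(\lambda)=\hat\rho_\bj(\lambda_1)\,\hat\rho_{\br-\bj}(\lambda_2).
\]

Now substitute $(\theta-h(\be),\theta-h^\vee(\be),-h)$ for $(\theta,\theta',t)$ in \eqref{cut} and pair with $\rho_\br$. On the support of $\rho_\br$ we have $h^\vee(\be)=0$. By \eqref{rhos} we get
\[
\Res\frac{e^{2s\cdot\theta}\,\Psi(s)\,z^{-\br}}{s_1\cdots s_N}=\sum_{0\le\bj\le\br}B_\bj(\theta,0)B_{\br-\bj}(\theta,0).
\]
Since $\bigwedge\d z_k/z_k=\Delta\bigwedge\d s_k/s_k$, the left side is the coefficient of $z^\br$ in $e^{2s\cdot\theta}\Psi/\Delta$. Taking square roots finishes the proof.
\end{proof}

\section{The geometric side of the trace formula for $\Sp(n)$}\label{ssp}

Let $\fo$ be a strict orbit of type $\br$, and let $\fo_d\subset\fo(F_S)$ be the $G(F_S)$-orbit with invariants $d$. Let $f\in C_c^\infty(\fg(F_S))$ be such that its support meets $\overline{\fo}(F_S)$ only in $\fo_d$. We will compute in two ways the integral
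\[
I(\theta)=\int_{G(F)\bsl G(\A)}\sum_{X}f(g^{-1}Xg)\,\d g,
\]
where $X$ runs over the elements of $\fo(F)$ with
\begin{equation}\label{cond}
h(U_{\be_k}(X),g)\le\theta_k\qquad(1\le k\le N).
\end{equation}
We assume that $|\theta_k-k(n+1)\tau|\le\delta\tau$, where $\delta>0$ is small and fixed. Quantities of size $O(e^{-\eps\tau})$ are called \emph{negligible}.

\subsection{Evaluation by the zeta function}

\begin{prop}\label{first}
Up to a negligible term,
\[
I(\theta)=\frac{2^{N|S|}}{(2c)^N}\int_{\fo_d}f(X)\Res\Big(e^{s\cdot(\theta-h_X(\be))}\,\xi_N^{\Sp}(s/2;d)\,\gamma^\br\,\Psi\Big)\,\d X .
\]
\end{prop}

\begin{proof}
The rational orbits are indexed by $d'\in(F^\times/(F^\times)^2)^N$. The connected centralizers are unipotent, of index $2^N$. Unfolding therefore gives the measure $2^{-N}\prod_v2^N\d X_v$ on each adelic orbit. By the product formula, the heights in \eqref{cond} are the entries of $\sum_vh_{X_v}(\be)$, where $X_v=g_v^{-1}Xg_v$.

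For $v\notin S$, apply \eqref{ind} to the Lagrangian inducing subspace, which has type $\br$. Thus
\[
X_v=\begin{pmatrix}Y&x\\0&-{}^tY\end{pmatrix},
\]
where $Y$ is integral of type $\br$ and $x$ is an independent random symmetric matrix. The annihilators of the $U_{\br-\be_k}(Y)$ form a flag. Its $k$-th member is spanned by the images of the vectors $X_v^{y_i-1}w_i$ with $i\le k$, where $w_i$ generates the $i$-th chain. On these vectors $x$ has Gram matrix $\operatorname{diag}(\alpha_1,\dots,\alpha_k)$.

In an integral basis adapted to this flag, $X_v$ therefore has the invariants $D_k(x)$. Scaling the $w_i$ over $\overline{F_v}$ so that $\alpha_i=\pm1$, we also get
\[
h_{X_v}(U_{\be_k})=h_Y(\be_k)-\tfrac12\log|D_k(x)|_v .
\]
We have $\Gamma_v(0)=\zeta_v(1)^N$. By Proposition~\ref{law}, the integral of $e^{-s\cdot h_{X_v}(\be)}$ against $2^N\d X_v$ is thus $\gamma_v(s)^\br\,\Gamma_v(s)^{-1}Z_v(s/2;d')$.

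Consequently $I(\theta)=2^{N|S|}\int f(X)\,\nu\{h\le\theta-h_X(\be)\}\,\d X$, where $\nu$ is a positive measure on $\R^N$ with
\[
\hat\nu(s)=2^{-N}\gamma(s)^\br\,\Gamma(s)^{-1}\xi_N^{\Sp}(s/2;d).
\]
Here $\gamma^\br/\Gamma$ is a product of nonnegative powers of the $\phi_{ij}$. By Proposition~\ref{cont}, $\hat\nu\prod s_k^{r_k+1}$ is the transform of a decaying distribution. Apply Lemma~\ref{tauber} with $\hat\nu_0=\prod s_k^{-r_k-1}$.
\end{proof}

\subsection{Evaluation by reduction theory}

Let $V_l$ be the span of the first $l$ basis vectors and $P_l=M_lN_l$ its stabilizer, so that $M_l=\GL(l)\times\Sp(n-l)$. We put
\[
f_l(X_M)=\int_{\bK_S}\int_{\fn_l(F_S)}f(k^{-1}(X_M+Z)k)\,\d Z\,\d k .
\]
For a type $\bi$ we put $l(\bi)=\sum ki_k$ and $t_T(\bi)=T(l(\bi))$. The function $t_T$ is concave.

\begin{prop}\label{secondway}
Up to a negligible term,
\[
I(\theta)=\sum_\bj\int_{\fo_\bj(F_S)}B_\bj(\theta-h_Y(\be),t_T-h_Y)\;J^T_{\fo'}\big(f_{l(\bj)}(Y,\cdot)\big)\,\d Y .
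\]
The sum is over the $\bj\ge0$ for which $\br-\bj$ is the type of a symplectic orbit $\fo'$.
\end{prop}

\begin{proof}
\emph{Step 1. Counting.} We work in $G$ or in $\GL(l)$. An element of a Siegel set is $g=\exp(H)g_0$, with $g_0$ in a compact set and $H_i-H_{i+1}$ bounded below. For $G$ we put $H_{n+1}=-H_n$. We normalize $H$ by $h(V_i,g)=H_1+\dots+H_i$. Every other subspace $U$ of dimension $i$ satisfies
\begin{equation}\label{gap}
h(U,g)\le h(V_i,g)-(H_i-H_{i+1})+O(1).
\end{equation}

Let $\Theta(H)$ be the product of the $e^{\beta(H)}$ over the positive roots. The measure is $O(\Theta(H)^{-1}\d H)$. If $X$ is rational and $g^{-1}Xg$ lies in a fixed compact set, its $\beta$-coordinate lies in a set of cardinality $\asymp\max(1,e^{\beta(H)})$. That coordinate vanishes if $\beta(H)$ is very negative. So there are $O(\Theta(H))$ such $X$.

Suppose that $H_i-H_{i+1}\ge y$ with $y$ large. Then all these $X$ preserve $V_i$. Given a hypersurface of bounded degree in each coset $X_M+\fn_i$, only $O(\Theta(H)e^{-y})$ of them lie on the hypersurfaces. This follows by counting the zeros of a polynomial in a product set. It applies to the $X$ for which $V_i$ is not inducing, since the rank of $\operatorname{ad}X$ drops there. By Poisson summation, the same bound holds for the error made in replacing the sums of $f$ over the cosets by integrals over $\fn_i(\A)$.

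Call $(g,X)$ \emph{bad} if, for some $i$, we have $H_i-H_{i+1}\ge\delta\max(\tau,\|H\|)$ and $V_i$ is not inducing. By the above, the total contribution of bad pairs is negligible.

\emph{Step 2. A bound for $H$.} Let $(g,X)$ be a pair that is not bad and satisfies \eqref{cond}. In the case of $\GL(l)$, we impose \eqref{cond} only for the $k$ occurring in the type of $X$, and we assume $h(V_l,g)\ge0$. We claim that
\begin{equation}\label{bound}
H_1\le(n+1)\tau+O(\delta\tau),\qquad \|H\|\le C\tau,
\end{equation}
with constants independent of $\delta$.

Let $i$ be the first index with $H_i-H_{i+1}\ge\delta\max(\tau,\|H\|)$. If there is none, the claim is clear for $G$, and we take $i=l$ for $\GL(l)$. Then $V_i$ is inducing, say of type $\bi$. By \eqref{second}, the second differences of the global heights for $X|_{V_i}$ are bounded below. Hence $h(V_i,g)\le\bi\cdot\theta+O(1)$, which gives
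\[
H_1\le(n+1)\tau+O(\delta\max(\tau,\|H\|)).
\]
Since $\|H\|\ll1+\max(H_1,0)$, the claim follows.

\emph{Step 3. The partition.} For $m_1\in\GL(l,\A)$, let $F^+(m_1)$ be $1$ if the function $U\mapsto h(U,m_1)-T(\dim U)$ on subspaces of $V_l$ is maximal at $V_l$, and $0$ otherwise. Group the terms of Arthur's partition \cite[Lemma 6.4]{A1} by the largest member of the flag. This gives, almost everywhere,
\[
1=\sum_{l=0}^n\ \sum_{g'\in P_l(F)\bsl G(F)g}F^+(m_1)\,F^{\Sp(n-l)}(m_2,T),
\]
where $(m_1,m_2)$ is the $M_l$-component of $g'$. We insert this in $I(\theta)$ and unfold. For $l=0$, condition \eqref{cond} is automatic, and \eqref{arthur} gives the term $\bj=0$.

Let $l>0$, and take $g$ in a Siegel set for $P_l$. Comparing $V_l$ with $V_{l\pm1}$ shows that $H_l-H_{l+1}\ge\tau$, so $g$ lies in a Siegel set for $G$. By Steps 1 and 2, we may assume that $\|H\|\le C\tau$ and that $V_l$ is inducing. Write $X=(Y,X')+Z$ with $Z\in\fn_l(F)$. By Lemma~\ref{subsp}, $Y$ has some type $\bj$ and $X'\in\fo'(F)$. By Step 1 for $\GL(l)$, we may also assume that $(m_1,Y)$ is not bad.

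\emph{Step 4. Removing conditions.} For $j_k>0$ we have $U_{\be_k}(X)=U_{\be_k}(Y)$. The conditions \eqref{cond} for these $k$ imply \eqref{bound}, by Step 2 for $\GL(l)$. We show that the other conditions can be dropped.

Suppose that $j_k=0$ and that $W=U_{\be_k}(X)$ violates \eqref{cond}. Then $h(W,g)\ge kH_1-O(\delta\tau)$. So the ordinary height of $W$ is $e^{O(\delta\tau)}$, and there are $e^{O(\delta\tau)}$ possibilities for $W$.

For fixed $W$, the equation $U_{\be_k}(X)=W$ is given on $\fo$ by polynomials of bounded degree. It cannot hold for generic $Z$. Otherwise $W$ would be killed by $\fn_l$ and by $(Y,X')$, hence contained in $\ker Y$, and it would be stable under the centralizer of $Y$. The only nonzero subspaces of this kind are the $U_{\be_i}(Y)$ with $j_i>0$, and none has dimension $k$. By Step 1, the violating elements contribute $O(\tau^ne^{O(\delta\tau)-\tau})$, which is negligible.

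\emph{Step 5. Conclusion.} The height conditions no longer involve $Z$. By Step 1, we may extend the sum to all $Z$ and replace it by an integral. This leaves an integral over $M_l(F)\bsl M_l(\A)$ with test function $f_l$. If $C$ is large enough, the restriction $\|H\|\le C\tau$ is now automatic.

For pairs $(m_1,Y)$ that are not bad, we may test the condition $F^+(m_1)=1$ on inducing subspaces only. Indeed, the weaker condition still gives $h(V_l,m_1)\ge0$, and hence \eqref{bound}. If $h-T$ is maximal at a subspace of dimension $0<i<l$, comparison with $V_{i\pm1}$ gives $H_i-H_{i+1}\ge\tau-O(1)$. By \eqref{gap} that subspace is $V_i$, which is then inducing.

After this replacement we restore the bad pairs, at negligible cost. We evaluate the integral over $m_1$ by Lemmas~\ref{unfold} and~\ref{tauber}, and the integral over $m_2$ by \eqref{arthur}. The errors are uniform, because $f_l$ has compact support on $(\fo_\bj\times\fo')(F_S)$.
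\end{proof}

\subsection{The coefficients}

\begin{proof}[Proof of Theorem~\ref{main} for $\Sp(n)$]
The main terms in Propositions~\ref{first} and~\ref{secondway} are polynomials in $(\theta,\tau)$ whose difference tends to zero on an open cone. So they are equal. We put $\tau=0$ and apply \eqref{density} and \eqref{ind}. Since $f$ is arbitrary on $\fo_d$ and the densities are continuous, we obtain for every $X\in\fo_d$
\begin{multline*}
\frac{2^{N|S|}}{(2c)^N}\Res\Big(e^{s\cdot(\theta-h_X(\be))}\xi_N^{\Sp}(s/2;d)\gamma^\br\Psi\Big)\\
=\sum_\bj\sum_UB_\bj(\theta-h_X(\be),-h_{X,U})\,\cD(X|_{U^\perp/U}).
\end{multline*}
Here $U$ runs over the $F_S$-rational inducing subspaces of type $\bj$. We take $X=X_\sigma$ from Proposition~\ref{points} and discard the null terms. This gives
\begin{equation}\label{key}
\frac{2^{N|S|}}{(2c)^N}\Res\Big(e^{s\cdot\theta}\xi_N^{\Sp}(s/2;d)\gamma^\br\Psi\Big)=\sum_\bj B_\bj(\theta,0)\,A_\bj,
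\end{equation}
where $A_\bj=\sum_Ua^{\Sp(U^\perp/U)}(S,X|_{U^\perp/U})$. The sum over $\bj$ is finite.

By Proposition~\ref{gen}, equation \eqref{key} says that
\[
\frac{2^{N|S|}}{(2c)^N}\Res\Big(\Phi\,\xi_N^{\Sp}(s/2;d)\gamma^\br\Psi\Big)=\sum_\bj A_\bj\,[z^\bj]\Big(\Phi\sqrt{\Psi/\Delta}\Big)
\]
for $\Phi=e^{s\cdot\theta}$, where $[z^\bj]$ denotes the coefficient of $z^\bj$. Both sides depend linearly on a finite jet of $\Phi$, and the exponentials span all jets. So the identity holds for every power series $\Phi$. The choice $\Phi=z^\bj\sqrt{\Delta/\Psi}$ yields
\[
A_\bj=\frac{2^{N|S|}}{(2c)^N}\Res\Big(\xi_N^{\Sp}(s/2;d)\,\gamma^{\br-\bj}\sqrt{\Psi\Delta}\Big).
\]

Now let $u$ be a unipotent element of any symplectic group, with invariants $(\bm,d)$. Put $r_k=\max(m_k,1)$ and $\bj=\br-\bm$. Apply the above to the strict orbit with invariants $(\br,d)$ in the group of rank $\sum kr_k$. For $k\in E$, the number $-d_{k-1}d_{k+1}$ is a square by construction. By Lemma~\ref{subsp}, there are $2^{|E||S|}$ subspaces $U$, and each gives the class of $u$ on $U^\perp/U$. Thus $A_\bj$ is $2^{|E||S|}$ times the coefficient of $u$.
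\end{proof}

\section{The geometric side of the trace formula for $\GSp(n)$}\label{sgsp}

\begin{proof}[Proof of Theorem~\ref{main} for $\GSp(n)$]
Put $G^*=\GSp(n)$. We keep $\fo_d$ and $f$, and define $I^*(\theta)$ as before, by integrating over $G^*(F)\bsl G^*(\A)^1$. With $g_\mu=\operatorname{diag}(I_n,\mu I_n)$, this means integrating over $G(F)\bsl G(\A)g_\mu$ and then averaging over $\mu\in\A^1/F^\times$.

Conjugation by $g_\mu$ multiplies the invariant $d'_k$ by $\mu^k$. Since $|\mu|=1$, the global heights are still the sums of the local heights $h_{X_v}(\be)$. So the proof of Proposition~\ref{first} gives the same formula on each coset, with $\xi_N(s/2;d,\mu)$. The average is the formula with $\xi_N^{\GSp}$.

On $G^*(\A)^1$, the function $F^{G^*}$ and the partition in Step 3 are given by the same inequalities as for $G$. The estimates of Step 1 are unchanged, since $g_\mu$ can be taken in a compact set. The intersection of the Levi subgroup with $G^*(\A)^1$ is $\GL(l,\A)\times\GSp(n-l,\A)^1$, with the product measure. Hence Proposition~\ref{secondway} holds for $I^*(\theta)$ with the same $B_\bj$ and with $J^T_{\fo'}$ formed for $\GSp(n-l)$.

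Finally, \eqref{density} holds for the similitude groups with their own coefficients and the same weight factors. So Proposition~\ref{points} applies, and we get \eqref{key} with $\xi_N^{\GSp}$ and the coefficients of the groups $\GSp$. The inversion is the same.
\end{proof}

\appendix
\section{The groups of rank two}

We check Theorem~\ref{main} against \cite[Theorem 7.5]{HW}. To convert their formulas to our measures, replace $\vol_{M_0}$ by $c^2$ and both $\vol_{M_1}$ and $\vol_{M_2}$ by $c\,\zeta(2)$. Then absorb the constants placed in front of their integrals $J_G$ into the coefficients.

Write $\zeta(1+s)=c/s+\mathfrak c+\mathfrak c's+\cdots$. For the regular class, \eqref{regular} gives
\[
\frac{\mathfrak c^2}2+\frac{3c\,\mathfrak c'}4+\sum_{\chi\ne1}\chi_S(\alpha)\Big(\frac{\mathfrak c}2L^S(1,\chi)+\frac c4(L^S)'(1,\chi)\Big).
\]

The minimal class has $\bm=(1,-1,1)$. Proposition~\ref{double} gives
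\[
\frac{\zeta(2)}2\sum_\chi\chi_S(\alpha)L^S(2,\chi).
\]

The subregular class has $\bm=(0,1)$. Use \eqref{poisson} with $k=1$. The terms in which $-d_2'$ is not a square have a simple pole at $s_1=0$, coming from $\chi=1$ and $\chi=\eta_1$. Their local factors at $s_1=0$ are those in the proof of \cite[Theorem 4.13]{HW}. If $-d_2\in(F_S^\times)^2$, there is one more polar term. Writing a split form as a product of linear forms, one finds that it equals
\[
2^{-|S|}\,\frac{\zeta(1+s_1)^2\,\zeta(2+2s_2)\,\zeta(3+2s_1+2s_2)}{\zeta(2+2s_1)\,\zeta(3+s_1+2s_2)}.
\]
The coefficient is therefore
\[
2^{|S|-1}\zeta(2)\Big\{\mathfrak C_F(S,-d_2)+{\sum_\chi}'\chi_S(d_1)L^S(1,\chi)+c\,\frac{\zeta'(3)}{\zeta(3)}\Big\}.
\]
Here $\mathfrak C_F$ is the constant term of the Shintani zeta function defined in \cite{HW}. The sum is over the quadratic $\chi\ne1$ unramified outside $S$ for which $\chi_S$ is attached to $-d_2$. The last term is present only if $-d_2\in(F_S^\times)^2$.

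These are the formulas of \cite{HW}, except that the arXiv version lacks the factor $c$ in the last term. That factor is needed. In the last display of the proof of \cite[Theorem 6.3]{HW}, the first member is unchanged when a place $v$ is added to $S$, whereas the last member is multiplied by $\zeta_v(1)$.

\end{document}
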